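# Compact Clifford–Klein forms of SU(2n,2)/Sp(n,1) and variations of Hodge structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe all compact Clifford–Klein forms of the symmetric spaces $SU(2n,2)/Sp(n,1)$, $n\ge2$. They correspond to compact quotients of spacelike complex hypersurfaces of negative bisectional curvature in indefinite complex hyperbolic space. Hence every such form fibers over a projective variety with ample canonical bundle, and Tholozan's geometric fibration conjecture holds for this family. The form is standard if and only if the variety gives equality in the Miyaoka–Yau inequality. The main step shows that a boundary map, a priori only continuous, extends holomorphically to the symmetric space of $SU(2n,2)$.

## 1. Introduction

Consider a reductive subgroup $H$ of a linear semisimple real Lie group $G$. A compact Clifford–Klein form of $G/H$ is a compact quotient $\Gamma\backslash G/H$ by a discrete subgroup acting properly and freely. It is *standard* if a finite-index subgroup of $\Gamma$ lies in a connected reductive subgroup that acts properly on $G/H$. Kobayashi's conjecture predicts that a space with a compact form has a standard one.

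Spaces with standard forms are scarce. The irreducible symmetric ones are listed in [KY, To]. For exceptional $G$, Bocheński, Jastrzębski and Tralle [BJT] showed that there are only the trivial ones; see also [BT]. Many other spaces have no compact form at all [KT, KMT].

For the spaces that remain, one wants to know *all* compact forms. These can be far from standard. For $SO(2n,2)/U(n,1)$ there are Zariski-dense deformations [Ka], and there are forms whose groups are not lattices in any Lie group [MST]. Tholozan [Th] conjectured that every compact form fibers over a closed aspherical manifold, with fibers translates of $K/K_H$, where $K_H\subset K$ are maximal compact subgroups of $H$ and $G$. This is known for the group manifolds $SO(n,1)$ [GK] and for $SO(2n,2)/U(n,1)$ [MST, KT].

We treat the family
$$X=SU(2n,2)/Sp(n,1),$$
whose standard forms come from $U(2n,1)$. To our knowledge, earlier work on its non-standard forms consists of the study of small deformations [KK] and a dynamical criterion of Kassel and Tholozan, recalled in Section 3.

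Let $\mathbf H$ be the space of negative lines in $\mathbb C^{d,2}$. A complex hypersurface $S\subset\mathbf H$ is *spacelike* if its tangent hyperplanes have signature $(d,1)$. It then inherits a Kähler metric and a variation of Hodge structure with Hodge numbers $(1,d,1)$.

**Theorem 1.** *Let $n\ge2$ and $d=2n$. A torsion-free discrete subgroup $\Gamma\subset SU(d,2)$ acts properly and cocompactly on $X$ if and only if it acts freely, properly and cocompactly on a connected spacelike complex hypersurface $S\subset\mathbf H$ of negative holomorphic bisectional curvature.*

*In this case $S$ is contractible, and $Y=\Gamma\backslash S$ is a smooth projective variety with ample canonical bundle. Moreover, $\Gamma\backslash X$ is a smooth bundle over $Y$ whose fibers are images of translates of $K/K_H$.*

**Theorem 2.** *For $\Gamma$ and $Y$ as in Theorem 1, the following are equivalent:*

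1. *the form $\Gamma\backslash X$ is standard;*
2. *a finite-index subgroup of $\Gamma$ is isomorphic to a uniform lattice in a simple Lie group of real rank one;*
3. *$\big(2(d+1)c_2(Y)-d\,c_1(Y)^2\big)\cdot K_Y^{d-2}=0$;*
4. *$\Gamma$ preserves a negative line in $\mathbb C^{d,2}$.*

In particular $\Gamma$ is always a Kähler group. By [CT], the real hyperbolic and Gromov–Thurston groups used in [Ka, MST] therefore never occur for $X$. Both theorems rest on the following one, which holds for odd $d$ as well.

**Theorem 3.** *Let $d\ge3$, and let $\Gamma\subset SU(d,2)$ be a torsion-free $P_1$-Anosov subgroup with $\dim\partial\Gamma=2d-1$. Then $\Gamma$ acts freely, properly and cocompactly on a closed, contractible, spacelike complex hypersurface of $\mathbf H$ of negative holomorphic bisectional curvature.*

Each isotropic plane contains exactly one limit point of $\Gamma$. We show that the resulting map satisfies the tangential Cauchy–Riemann equations and a complex Burgers equation. Its holomorphic extension has image $S$.

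This is an analogue of the Kerr theorem of twistor theory [Pe], with no smoothness assumed. Counting Anosov elements by the volume of their shadows is a method of [PSW], and Proposition 2 is close in spirit to the entropy rigidity of [KZ]. The gradient argument of Section 5.2 is modeled on one of Filip [Fi].

We do not decide whether non-standard forms of $X$ exist for $n\ge2$; Theorems 1 and 2 turn this into a question about projective varieties. Kobayashi's conjecture itself is not settled here. Our method does not apply to $n=1$, the anti-de Sitter case studied in [Ze].

## 2. Preliminaries

### 2.1. Planes in $\mathbb C^{d,2}$

Let $d\ge3$, $V=\mathbb C^{d,2}$ and $G=SU(d,2)$. The Hermitian form $\langle\ ,\rangle$ is linear in the first variable. Choose a basis consisting of null vectors $e_{\pm1},e_{\pm2}$ with $\langle e_i,e_{-i}\rangle=1$ and $d-2$ orthonormal positive vectors. Let $|\cdot|$ be the norm for which this basis is orthonormal, and $K\subset G$ its stabilizer. Put $V'=\{e_1,e_{-1}\}^\perp$ and $z_1=\langle\cdot,e_{-1}\rangle$.

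Every $g\in G$ has a Cartan decomposition $g=kak'$ with
$$a=\operatorname{diag}(e^{\lambda_1},b,e^{-\lambda_1}),\qquad b=\operatorname{diag}(e^{\lambda_2},1,\dots,1,e^{-\lambda_2}),\qquad \lambda_1\ge\lambda_2\ge0 .$$
We call $ke_1$ the *top line* of $g$ and $k\operatorname{span}(e_1,e_2)$ its *top plane*.

Let $D=G/K$ be the space of negative planes, and $\Sigma$ the connected manifold of isotropic planes, of real dimension $4d-4$. Fix an isotropic plane $L_\infty$. In suitable coordinates, the planes transverse to $L_\infty^\perp$ are the graphs
$$\{(v,Av,-Mv):v\in\mathbb C^2\},\qquad A\in\mathbb C^{(d-2)\times2},\quad M\in\mathbb C^{2\times2}.$$
This *Siegel chart* contains all of $D$, which is the convex domain $M+M^*>A^*A$. The equation of $\Sigma$ is $M+M^*=A^*A$. The unipotent radical of the stabilizer of $L_\infty$ acts by complex affine maps, transitively on the part of $\Sigma$ in the chart.

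The complex tangent space of $\Sigma$ at $L$ is $\operatorname{Hom}(L,L^\perp/L)$; we call its vectors *horizontal*. In the chart, the horizontal fields of type $(1,0)$ are spanned by
$$W_{i\beta}=\frac{\partial}{\partial A_{i\beta}}+\sum_\alpha\overline{A_{i\alpha}}\frac{\partial}{\partial M_{\alpha\beta}},\qquad \alpha,\beta\in\{0,1\}.$$

### 2.2. Spacelike hypersurfaces

Over a spacelike hypersurface $S$ there is an orthogonal splitting $V=\mathcal L\oplus E\oplus\mathcal Q$. Here $\mathcal L$ is the tautological line, $\mathcal L\oplus E$ is the tangent hyperplane, and $\mathcal Q$ is a negative line. Choose $p\in\mathcal L$ and $q\in\mathcal Q$ of square $-1$, and use $p$ to identify $TS=\operatorname{Hom}(\mathcal L,E)$ with $E$. On $E$ we use the norm given by $\langle\ ,\rangle$.

Suppose that $p$, $q$ and $\eta\in E$ are parallel for the induced unitary connections along a curve with velocity $\xi$. Then, as vectors of $V$,
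$$\dot p=\xi,\qquad \dot\eta=\langle\eta,\xi\rangle p+\mathrm{II}(\xi,\eta)q,\qquad \dot q=\Phi\xi .\tag{1}$$
The second fundamental form $\mathrm{II}$ is a holomorphic section of $\operatorname{Sym}^2T^*S\otimes\operatorname{Hom}(\mathcal L,\mathcal Q)$. The antilinear map $\Phi$ is defined by $\langle\eta,\Phi\xi\rangle=\mathrm{II}(\xi,\eta)$.

Since $V$ is flat, the curvatures of $\mathcal L$, $\mathcal Q$ and $TS$ on $(\xi,\bar\xi)$ are respectively
$$|\xi|^2,\qquad -|\Phi\xi|^2,\qquad R_\xi\eta=-|\xi|^2\eta-\langle\eta,\xi\rangle\xi+\mathrm{II}(\xi,\eta)\Phi\xi .\tag{2}$$
The curvature form $\omega$ of $\mathcal L$ is the Kähler form. The bisectional curvature of unit vectors $\xi,\eta$ is
$$-1-|\langle\xi,\eta\rangle|^2+|\mathrm{II}(\xi,\eta)|^2.\tag{3}$$

### 2.3. Anosov subgroups and shadows

A finitely generated group $\Gamma\subset G$ is *$P_1$-Anosov* if $\lambda_1(\gamma)-\lambda_2(\gamma)\ge c|\gamma|-C$, where $|\gamma|$ is the word length and $c>0$. We use the following facts [KLP, BPS]. The group $\Gamma$ is hyperbolic, and $\partial\Gamma$ is identified equivariantly with a compact set $\Lambda$ of null lines. Distinct points of $\Lambda$ are not orthogonal. If $\gamma_j\to x\in\partial\Gamma$, the top lines of $\gamma_j$ converge to $x$.

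Assume $\Gamma$ is non-elementary, so that it acts minimally on $\Lambda$. Let $\Gamma_j$ be the set of elements of length $j$. Using Gromov products, define the *shadow*
$$O_R(\gamma)=\{x\in\Lambda:(\gamma^{-1}|\gamma^{-1}x)\le R\}.$$
The following properties of hyperbolic groups are standard, for $R\ge R_0$.

- **(S1)** The shadows $O_R(\gamma)$, $\gamma\in\Gamma_j$, cover $\Lambda$. They are comparable to visual balls of radius $e^{-\kappa j}$.
- **(S2)** Suppose $O_R(\gamma)$ meets $O_R(\gamma')$ and $|\gamma'|\ge|\gamma|$. Write $\gamma'=\gamma\gamma''$. Then $(\gamma^{-1}|\gamma'')$ and $|\gamma|+|\gamma''|-|\gamma'|$ are bounded in terms of $R$. Moreover $O_R(\gamma')\subset O_{R'}(\gamma)$, with $R'$ depending only on $R$. In particular the cover in (S1) has bounded multiplicity.
- **(S3)** There is a finite set $F\subset\Gamma$ such that, for all $\gamma,\gamma''$, some $f\in F$ makes $(\gamma^{-1}|f\gamma'')$ uniformly bounded.

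Implied constants in $\lesssim$ and $\asymp$ never depend on $\gamma$ or $j$.

## 3. The Kassel–Tholozan criterion and counting shadows

**Theorem 4** ([KT], Theorem 1.11 and Table 1). *Let $d=2n$. A discrete subgroup of $G$ acts properly and cocompactly on $X$ if and only if it is $P_1$-Anosov and its boundary has covering dimension $2d-1$.*

In Sections 3 and 4, $\Gamma$ is as in Theorem 3.

### 3.1. The boundary map

An isotropic plane $L\not\subset e_{-1}^\perp$ is spanned by vectors
$$x=(1,\zeta,-\tfrac12\langle\zeta,\zeta\rangle+it),\qquad \tilde w=(0,w,-\langle w,\zeta\rangle),\tag{4}$$
where $\zeta\in V'$, $t\in\mathbb R$, and $w\in V'$ is a null vector with $|w|=1$. Thus these planes form a bundle over the sphere $\Theta\cong S^{2d-3}$ of null lines of $V'$. The fiber over $w$ is $N/N_w\cong\mathbb R^{2d-1}$, where $N=\{(\zeta,t)\}$ is the Heisenberg group and $N_w=\mathbb Cw\times\{0\}$.

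**Proposition 1.** *Every $L\in\Sigma$ contains exactly one point $s(L)$ of $\Lambda$. The map $s:\Sigma\to\Lambda$ is continuous and equivariant.*

*Proof.* Uniqueness holds because $L$ is isotropic. Conjugate $\Gamma$ so that $\mathbb Ce_{-1}\in\Lambda$, and fix $w$. Each other point of $\Lambda$ lies in a plane of the fiber over $w$. This gives a continuous injection $\Lambda\setminus\{\mathbb Ce_{-1}\}\to\mathbb R^{2d-1}$.

A compact subset of $\mathbb R^{2d-1}$ of dimension $2d-1$ has interior points. So $\Lambda$ has an open subset homeomorphic to $\mathbb R^{2d-1}$, and by minimality it is a closed manifold.

The pairs $(x,L)$ with $x\in\Lambda$ and $x\subset L$ then form a closed manifold of dimension $4d-4$, which injects into $\Sigma$. By invariance of domain this injection is a homeomorphism. ∎

**Lemma 1.** *Either $\Lambda$ is the set of null lines orthogonal to a negative vector, or $\Lambda$ spans $V$ and $\lambda_2$ is unbounded on $\Gamma$.*

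*Proof.* Suppose $\Lambda\subset u^\perp$ with $u\ne0$. A null line of $u^\perp$ other than $\mathbb Cu$ lies in an isotropic plane not contained in $u^\perp$. By Proposition 1 it belongs to $\Lambda$. So $u^\perp$ contains no isotropic plane, and $u$ is negative.

Suppose now that $\Lambda$ spans $V$. A nonzero subspace invariant under a finite-index subgroup is not orthogonal to $\Lambda$. By contraction and minimality it contains $\Lambda$. Hence the identity component $G_1$ of the Zariski closure of $\Gamma$ is irreducible, and so it is reductive with compact center.

Choose a Cartan involution of $G$ preserving $G_1$, given by a plane $P\in D$. The non-compact part $\mathfrak p_1$ of the Lie algebra of $G_1$ is a nonzero real subspace of $\operatorname{Hom}(P,P^\perp)$. Suppose all its elements had rank at most one. They would then have a common kernel line $\ell\subset P$ or a common image line $\ell\subset P^\perp$. So $\ell$, respectively $P\oplus\ell$, would be $G_1$-invariant, which is impossible.

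Thus $\lambda_2$ is nonzero on a dense subset of a Cartan subspace of $G_1$. The limit cone of a Zariski-dense subgroup has nonempty interior [Be], so $\lambda_2$ is unbounded on $\Gamma$. ∎

From now until the end of Section 4, we assume the second alternative.

### 3.2. Volumes of shadows

Let $\Omega_\varepsilon$ be the compact set of $L\in\Sigma$ on which $z_1$ has norm at least $\varepsilon$. For such $L$ we may take $\zeta$ and $t$ in (4) bounded. For $\gamma=kak'$ put
$$g_\gamma=ka,\qquad \Sigma_\varepsilon(\gamma)=g_\gamma\Omega_\varepsilon,\qquad \beta_\gamma(g_\gamma L)=|bw|^{-1},$$
where $w$ is attached to $L$ by (4). Note that $e^{-\lambda_2}\le\beta_\gamma\le e^{\lambda_2}$.

**Lemma 2.** *The following hold for all sufficiently long $\gamma$.*

1. *For each $R$ there is $\varepsilon>0$ such that $|z_1|\ge\varepsilon$ on the unit vectors of the lines in $g_\gamma^{-1}O_R(\gamma)$. In particular $s^{-1}O_R(\gamma)\subset\Sigma_\varepsilon(\gamma)$.*
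2. *For each $\varepsilon$ there is $R$ such that $\Sigma_\varepsilon(\gamma)\subset s^{-1}O_R(\gamma)$.*

*Moreover, for any $\gamma,\gamma''$ with $(\gamma^{-1}|\gamma'')$ bounded,*
$$\lambda_1(\gamma\gamma'')\ge\lambda_1(\gamma)+\lambda_1(\gamma'')-C,\qquad \lambda_2(\gamma\gamma'')\ge\lambda_2(\gamma'')-\lambda_2(\gamma)-C.\tag{5}$$

*Proof.* We have $g_\gamma^{-1}=k'\gamma^{-1}$, and $k'^{-1}e_{-1}$ is the top line of $\gamma^{-1}$. Consider sequences along which $\gamma^{-1}\to x^-$ and $\gamma^{-1}x\to x'$. Their Gromov products are bounded if and only if $x'\ne x^-$, that is, if and only if $x'\not\perp x^-$. This gives 1 by compactness. An isotropic plane $L'\not\perp x^-$ does not contain $x^-$, so $s(L')\neq x^-$. This gives 2.

For (5) we may assume that both elements are long. The same argument shows that $|z_1|\ge\varepsilon$ on the image under $k'$ of the top line of $\gamma''$. This gives the first inequality. By (4), $\gamma$ multiplies area on the top plane of $\gamma''$ by a factor $\gtrsim e^{\lambda_1(\gamma)-\lambda_2(\gamma)}$. Hence
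$$(\lambda_1+\lambda_2)(\gamma\gamma'')\ge(\lambda_1+\lambda_2)(\gamma'')+(\lambda_1-\lambda_2)(\gamma)-C.$$
Subtracting $\lambda_1(\gamma\gamma'')\le\lambda_1(\gamma)+\lambda_1(\gamma'')$ gives the second inequality. ∎

Give $\Sigma$ its $K$-invariant probability measure, and put $m(\gamma)=e^{-2d\lambda_1(\gamma)}$.

**Lemma 3.** *For each small $\varepsilon$,*
$$\operatorname{vol}\Sigma_\varepsilon(\gamma)\asymp m(\gamma)e^{2\lambda_2(\gamma)},\qquad \int_{\Sigma_\varepsilon(\gamma)}\beta_\gamma^{-1}\lesssim m(\gamma)e^{\lambda_2(\gamma)}.$$

*Proof.* We may assume $k=1$. The element $a$ acts on $N$ by $(\zeta,t)\mapsto(e^{-\lambda_1}b\zeta,e^{-2\lambda_1}t)$, with Jacobian $e^{-(2d+2)\lambda_1}$. It maps $N_w$ to $N_{bw}$ with Jacobian $e^{-2\lambda_1}|bw|^2$. So it maps the fiber over $w$ to the fiber over $bw$ with Jacobian $m(\gamma)\beta_\gamma^2$.

Since $e^{-\lambda_1}\|b\|\le1$, the sets $a\Omega_\varepsilon$ lie in a fixed compact subset of the bundle. There the volume is comparable to the product of Haar measure on the fibers with the round measure on $\Theta$. The fibers of $\Omega_\varepsilon$ have measure $\asymp1$.

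Over the unit vector $w_1=bw/|bw|$ we have $\beta_\gamma=|b^{-1}w_1|$. Therefore the two quantities are comparable to $m(\gamma)\int_\Theta|b^{-1}w_1|^r\,dw_1$, with $r=2$ and $r=1$ respectively. These integrals are $\asymp e^{r\lambda_2}$. ∎

Let $\nu=s_*\operatorname{vol}$. After enlarging $R_0$, Lemmas 2 and 3 give
$$\nu(O_R(\gamma))\asymp m(\gamma)e^{2\lambda_2(\gamma)}\quad(R\ge R_0),\qquad \sum_{\gamma\in\Gamma_j}m(\gamma)e^{2\lambda_2(\gamma)}\lesssim1.\tag{6}$$
By (S1) and (S2), $\nu$ is a doubling measure for a visual metric.

**Proposition 2.** *As $j\to\infty$, the sums $\sum_{\gamma\in\Gamma_j}m(\gamma)e^{\lambda_2(\gamma)}$ tend to $0$.*

*Proof.* By (6) and the Cauchy–Schwarz inequality, it suffices to show that $\sum_{\Gamma_j}m(\gamma)\to0$. Fix $T>0$, and call $\gamma$ *good* if $\lambda_2(\gamma)\ge T$.

We first show that the $R_0$-shadows of good elements cover $\nu$-almost all of $\Lambda$. Let $\Lambda_0$ be the uncovered set, and let $x\in\Lambda_0$. For each $j$ choose $\gamma\in\Gamma_j$ with $x\in O_{R_0}(\gamma)$. Then $\lambda_2(\gamma)<T$.

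Since $\lambda_2$ is unbounded, (S3) and (5) give one element $\gamma_0$ such that, for each such $\gamma$, some $\gamma'=\gamma f\gamma_0$ with $f\in F$ is good. The shadow $O_{R_0}(\gamma')$ misses $\Lambda_0$. By (6) it occupies a proportion at least $c$ of $O_R(\gamma)$, where $c>0$ and $R$ do not depend on $j$. Hence $x$ is not a density point of $\Lambda_0$, and $\nu(\Lambda_0)=0$.

Now list the good elements by increasing length. Keep an element when its $R_0$-shadow is disjoint from the $R_0$-shadows of those already kept. By (6), the kept elements $\gamma_*$ satisfy
$$\sum m(\gamma_*)\lesssim e^{-2T}.$$
By (S2), their $R_1$-shadows cover almost all of $\Lambda$, with $R_1$ independent of $T$. Choose finitely many of these shadows whose union $U$ has measure at least $1-e^{-2T}$.

Let $j$ be large. The elements of $\Gamma_j$ whose $R_0$-shadows miss $U$ contribute $\lesssim e^{-2T}$ to the sum, by (6) and bounded multiplicity. Those whose shadows meet a given $O_{R_1}(\gamma_*)$ have the form $\gamma_*\gamma''$, where $|\gamma''|$ takes boundedly many values. By (5) and (6) they contribute $\lesssim m(\gamma_*)$.

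Thus $\limsup_j\sum_{\Gamma_j}m(\gamma)\lesssim e^{-2T}$, with a constant independent of $T$. Let $T\to\infty$. ∎

## 4. Analyzing the boundary map and the second step of the proof

### 4.1. Two differential equations

Fix $L_0\in\Sigma$. Choose a Siegel chart centered at $L_0$, and a basis $v_0,v_1$ of $\mathbb C^2$ such that $s(L_0)$ lies over $v_0$. Near $L_0$, the line $s(L)$ lies over $v_0+\sigma(L)v_1$ for a continuous function $\sigma$.

**Proposition 3.** *Near $L_0$, in the sense of distributions,*
$$\overline{W}_{i\beta}\,\sigma=0,\qquad W_{i1}\sigma=W_{i0}(\sigma^2/2).\tag{7}$$

*Proof.* We approximate $s$ by gluing exact solutions. Fix a negative vector $u\in V'$, and put
$$s_\gamma(L)=L\cap(g_\gamma u)^\perp .$$
Let $\sigma_\gamma$ be the corresponding coordinate. It is holomorphic in the $d\times2$ matrix $Z=\binom AM$. Differentiating the equation of the hyperplane gives $\partial\sigma_\gamma/\partial Z_{l1}=\sigma_\gamma\,\partial\sigma_\gamma/\partial Z_{l0}$ for every row $l$. So $\sigma_\gamma$ satisfies (7).

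Choose $\varepsilon$ with $s^{-1}O_{R_0}(\gamma)\subset\Sigma_\varepsilon(\gamma)$ for long $\gamma$. We claim that on $\Sigma_{\varepsilon/2}(\gamma)$, near $L_0$,
$$|\sigma_\gamma-\sigma|\lesssim e^{-\lambda_1}\beta_\gamma^{-1}\le e^{\lambda_2-\lambda_1},\qquad |d\sigma_\gamma|\lesssim e^{\lambda_2}\beta_\gamma^{-1}.\tag{8}$$

Write $g_\gamma^{-1}L$ as in (4). Both $g_\gamma^{-1}s(L)$ and $g_\gamma^{-1}s_\gamma(L)$ are spanned by vectors $x+c\tilde w$ with $c$ bounded. For the first this is Lemma 2, and for the second it follows from $|\langle w,u\rangle|\asymp1$. Since $|ax|\asymp e^{\lambda_1}$ and $|a\tilde w|\asymp\beta_\gamma^{-1}$, the first estimate follows.

The functional $\langle\cdot,g_\gamma u\rangle$ has norm $\lesssim e^{\lambda_2}$. Its restriction to $L$ has norm $\gtrsim\beta_\gamma$, as one sees by evaluating it on $g_\gamma\tilde w$. As $\sigma_\gamma$ is bounded, the second estimate follows by differentiating its formula as a quotient.

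Choose a smooth function $\chi\ge0$ on $\Sigma$, equal to $1$ on $\Omega_\varepsilon$ and supported in $\Omega_{\varepsilon/2}$. For $\gamma\in\Gamma_j$ put
$$\chi_\gamma=\chi\circ g_\gamma^{-1},\qquad \rho_\gamma=\chi_\gamma\Big/\sum_{\gamma'\in\Gamma_j}\chi_{\gamma'},\qquad \sigma^j=\sum_{\gamma\in\Gamma_j}\rho_\gamma\sigma_\gamma .$$
By (S1) and (8), $\sigma^j\to\sigma$ uniformly near $L_0$.

The group $G$ acts isometrically on the positive spaces $L^\perp/L$. Hence $dg_\gamma^{-1}$ has norm $\lesssim e^{\lambda_1}$ on horizontal vectors. By Lemma 2 and (S2), the supports of the $\chi_\gamma$ have bounded multiplicity, and $\lambda_1$ varies boundedly between elements whose supports meet. So $|W\rho_\gamma|\lesssim e^{\lambda_1(\gamma)}$ for every bounded horizontal field $W$.

Since $\sum W\rho_\gamma=0$, we have
$$W\sigma^j=\sum\rho_\gamma W\sigma_\gamma+\sum(W\rho_\gamma)(\sigma_\gamma-\sigma).$$
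By (8) and Lemma 3, the last sum has $L^1$ norm $\lesssim\sum_{\Gamma_j}m(\gamma)e^{\lambda_2(\gamma)}$. This tends to zero by Proposition 2. Taking $W=\overline W_{i\beta}$ gives the first equation.

Taking $W=W_{i1}-\sigma^jW_{i0}$ gives
$$W_{i1}\sigma^j-\sigma^jW_{i0}\sigma^j=\sum\rho_\gamma(\sigma_\gamma-\sigma^j)W_{i0}\sigma_\gamma+o(1)\quad\text{in }L^1.$$
The factors $\sigma_\gamma-\sigma^j$ tend to zero uniformly on the supports of the $\rho_\gamma$. The function $\sum\rho_\gamma|W_{i0}\sigma_\gamma|$ is bounded in $L^1$ by (8), Lemma 3 and (6). The second equation follows. ∎

### 4.2. Holomorphic extension

Fix a sequence $\gamma_j\in\Gamma$ with $\lambda_2(\gamma_j)\to\infty$ whose $K$-components converge. Let $x^+\subset L^+$ be the limits of its top lines and top planes. Let $x^-\subset L^-$ be the corresponding limits for $\gamma_j^{-1}$. Then $x^\pm\in\Lambda$, and $s(L^+)=x^+$. Moreover $\gamma_j\to L^+$ uniformly on compact subsets of the Siegel chart with $L_\infty=L^-$.

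**Proposition 4.** *The map $s$ extends to a $\Gamma$-equivariant holomorphic map $s:D\to\mathbf H$ with $s(P)\subset P$, continuous at every point of $\Sigma$. If $P,P'\in D$ and $s(P)\subset P'$, then $s(P')=s(P)$.*

*Proof.* By (7), $\sigma$ is a continuous CR function. By the Baouendi–Treves theorem ([BER], §2.4), near $L_0$ it is a uniform limit of holomorphic polynomials.

Let $y,y'\in\mathbb C^2$ be small, and let $e\in\mathbb C^{d-2}$ be a unit vector; here we use $d\ge3$. The disc
$$A(\tau)=e\,(\tau y^*+\tau^2y'^*),\qquad M(\tau)=\tfrac12(yy^*+y'y'^*)+\tau\,yy'^*,\qquad|\tau|\le1,$$
has its boundary in $\Sigma$. The centers of these discs and of their small unipotent translates fill a neighborhood of $L_0$ in $\overline D$. By the maximum principle, the polynomials converge uniformly on that neighborhood. So $s$ extends locally, and the local extension is unique.

Let $\tilde s$ be the local extension near $L^+$. On each large ball in the chart with $L_\infty=L^-$, intersected with $\overline D$, the maps $\gamma_j^{-1}\tilde s\gamma_j$ are defined for large $j$. They extend $s$, so they agree with one another. This defines $s$ on $D$. By uniqueness it is equivariant and agrees with every local extension.

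Near $L_0$ consider the holomorphic functions
$$B_i=\frac{\partial\sigma}{\partial A_{i1}}-\sigma\frac{\partial\sigma}{\partial A_{i0}},\qquad B'_\alpha=\frac{\partial\sigma}{\partial M_{\alpha1}}-\sigma\frac{\partial\sigma}{\partial M_{\alpha0}}.$$
Evaluate them at $(A,M+tI)$, with $(A,M)\in\Sigma$, and let $t\to0^+$. The second equation in (7) says that $B_i+\sum_\alpha\overline{A_{i\alpha}}B'_\alpha$ tends to zero as a distribution. Applying $\overline W_{i\alpha}$ shows that $B'_\alpha$ tends to zero, and hence so does $B_i$.

A holomorphic function of tempered growth on a wedge vanishes if its boundary distribution does ([BER], Chapter VII). Thus $B_i=B'_\alpha=0$. Equivalently, $ds_P$ kills every element of $\operatorname{Hom}(P,V/P)$ that vanishes on $s(P)$. By analytic continuation this holds throughout $D$.

Finally let $p=s(P)$, with coordinate $\sigma_0$. The negative planes containing $p$ form a ball, on which the column $Z_{\cdot0}+\sigma_0Z_{\cdot1}$ is constant. Along a path in this ball the equations just proved give
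$$\dot\sigma=(\sigma-\sigma_0)\sum_l\frac{\partial\sigma}{\partial Z_{l0}}\dot Z_{l1}.$$
By uniqueness for linear differential equations, the set where $s=p$ is open. It is also closed, so it is the whole ball. ∎

### 4.3. The hypersurface

**Proposition 5.** *The image $S=s(D)$ is a closed, contractible, spacelike complex hypersurface of $\mathbf H$. The group $\Gamma$ acts properly on it.*

*Proof.* By Proposition 4, each negative projective line $\mathbb P(P)$ meets $S$ in exactly the point $s(P)$. In particular $S$ is closed in $\mathbf H$.

Given $p\in S\cap\mathbb P(P)$, choose another point of $\mathbb P(P)$. The nearby lines through that point foliate a neighborhood of $p$, and $S$ is a holomorphic section of this foliation. So $S$ is a smooth hypersurface, transverse to every negative line. The map $D\to S$ is a bundle of balls, so $S$ is contractible.

We claim that
$$S\cap x^\perp=\emptyset\qquad\text{for all }x\in\Lambda.\tag{9}$$
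The closure of $S$ contains $\Lambda$, so $S\not\subset x^\perp$. By Hurwitz's theorem, the set of $x$ for which (9) fails is open. It is invariant, so by minimality it suffices to treat $x=x^-$.

Suppose $p\in S\cap(x^-)^\perp$. By Hurwitz's theorem again, there are $p_j\to p$ in $S$ with $p_j$ orthogonal to the top line of $\gamma_j^{-1}$. The negative line $p$ is not orthogonal to $L^-$. Since $\lambda_2(\gamma_j)\to\infty$, the Cartan decomposition shows that $\gamma_jp_j$ converges to a point of $\mathbb P(L^+)$ different from $x^+$.

On the other hand, choose negative planes $P_j\supset p_j$ converging in $D$. Then $\gamma_jP_j\to L^+$, so $\gamma_jp_j=s(\gamma_jP_j)\to x^+$. This contradiction proves (9).

By (9), every divergent sequence in $\Gamma$ has a subsequence converging to a point of $\Lambda$, uniformly on compact subsets of $S$. Thus the action is proper.

It remains to show that $S$ is spacelike. Represent $p\in S$ by a vector. By transversality, the form is positive semidefinite on the intersection of $p^\perp$ with the tangent hyperplane. Suppose this intersection contains a null vector $y\ne0$. The line spanned by $p$ and $y$ is then tangent to $S$, and it is a limit of negative lines.

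If $p$ were an isolated point of its intersection with $S$, nearby negative lines would meet $S$ at least twice, counting multiplicity. This is impossible. So all the negative points $p+ty$, $t\in\mathbb C$, belong to $S$. By (9), $y$ is orthogonal to $\Lambda$, although $\Lambda$ spans $V$. ∎

## 5. Proofs of the theorems

### 5.1. Proof of Theorem 3

In the first case of Lemma 1, let $S$ be the ball of negative lines in $u^\perp$. In the second case, use Proposition 5. In both cases $\Gamma$ acts freely and properly on a contractible manifold of real dimension $2d$. Its cohomological dimension is $\dim\partial\Gamma+1=2d$ by [BM], so $Y=\Gamma\backslash S$ is compact. It remains to bound the curvature.

Work on the compact bundle over $Y$ of unitary frames $(p,f_1,\dots,f_d,q)$. For $r=1,2$ put
$$U=\big(\mathrm{II}(f_j,f_k)\big)_{j,k\le r},\qquad \tau=\sum_{j\le r}|\Phi f_j|^2,\qquad w=\log|\det U|^2 .$$
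Let $\mathcal B_\xi$ be the vector field of parallel transport along the geodesic with tangent $\xi$, and let $\Delta=\sum_{j\le r}(\mathcal B_{f_j}^2+\mathcal B_{if_j}^2)$.

Since $\mathrm{II}$ is holomorphic, (2) gives
$$(\nabla_{\bar f_j}\nabla_{f_j}\mathrm{II})(\eta,\eta')=\mathrm{II}(R_{f_j}\eta,\eta')+\mathrm{II}(\eta,R_{f_j}\eta')+(1+|\Phi f_j|^2)\,\mathrm{II}(\eta,\eta').$$
Also
$$\sum_{j\le r}\mathrm{II}(R_{f_j}f_k,f_l)=-(r+1)U_{kl}+\sum_{j\le r}U_{kj}\langle\Phi f_j,\Phi f_l\rangle .$$
Take the trace against $U^{-1}$. Where $\det U\ne0$, we find that $\Delta w$ is a positive constant times
$$2\big(\tau-r(r+1)\big)+r(r+\tau)=(r+2)(\tau-r).\tag{10}$$

For $r=1$, evaluation at a maximum of $w$ gives $\|\mathrm{II}\|\le1$. Suppose that the bisectional curvature is not negative. By (3) there are orthonormal $f_1,f_2$ with $|\mathrm{II}(f_1,f_2)|=1$. Then $|\det U|=1$ for $r=2$, and this is its maximal value.

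Take $r=2$ from now on. Since $\tau\ge\sum|U_{jk}|^2\ge2|\det U|$, formula (10) gives $\Delta w\ge cw$ for a constant $c>0$, while $w\le0$. Bony's maximum principle [Bo] says that the set $\{w=0\}$ is then invariant under the flows of the fields whose squares make up $\Delta$.

On this set $\Delta w\le0$, so $\tau=2$. Hence $U$ is unitary and $\Phi$ preserves $\operatorname{span}(f_1,f_2)$. Put $\dot U=\mathcal B_{f_1}U$. By holomorphy, $\mathcal B_{if_1}U=i\dot U$. Thus both $U^*\dot U$ and $iU^*\dot U$ are skew-Hermitian, and $\dot U=0$.

Follow the geodesic with tangent $f_1$ from our initial frame, where $U_{11}=U_{22}=0$ and $|U_{12}|=1$. The equations (1) have constant coefficients:
$$\dot p=f_1,\qquad \dot f_1=p,\qquad \dot q=\overline{U_{12}}f_2,\qquad \dot f_2=U_{12}q,\qquad \dot f_k=0\quad(k>2).$$
So the frame moves by elements $g_t\in G$ with $\lambda_1(g_t)$ and $\lambda_2(g_t)$ both equal to $t+O(1)$. Since $Y$ is compact, $g_t\in\Gamma\mathcal C$ for a fixed compact set $\mathcal C\subset G$. This contradicts the Anosov property. ∎

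### 5.2. Proof of Theorem 1

One implication follows from Theorems 4 and 3. For the converse, let $S$ be as in the statement. Its metric is complete. By (3) and the compactness of $Y$, there is $c>0$ such that
$$|f_1+\Phi f_2|\ge c\qquad\text{for all orthonormal }f_1,f_2\in E.\tag{11}$$

View $X$ as a $G$-orbit of antilinear maps $J$ satisfying $J^2=-1$ and $\langle Jv,Jv'\rangle=\langle v',v\rangle$. For $y\in S$ put $P(y)=\mathcal L_y\oplus\mathcal Q_y\in D$. Define
$$\mathcal X=\{(y,J)\in S\times X:JP(y)=P(y)\}.$$
This is the pullback of the bundle $G/K_H\to G/K$. It has the same dimension as $X$, and its fibers project to translates of $K/K_H$. We show that the projection $\mathcal X\to X$ is a diffeomorphism.

A nonzero vector in the kernel of its differential gives a unit vector $\xi\in T_yS$ such that $dP(\xi)$ commutes with $J$. By (1), $dP(\xi)$ sends $p$ to $\xi$ and $q$ to $\Phi\xi$. Since $Jp$ is a unit multiple of $q$, the vector $\Phi\xi$ is a unit multiple of $J\xi$. It is therefore a unit vector orthogonal to $\xi$, contrary to (11). So the projection is a local diffeomorphism.

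Fix $J$ and put $\varphi(y)=|\langle p,Jq\rangle|$. We have $Jp\perp p$, $Jq\perp q$ and $Jp\perp Jq$. Hence the $E$-components of $Jq$ and $-Jp$ are
$$\sqrt{\varphi^2-1}\,f_1\quad\text{and}\quad\sqrt{\varphi^2-1}\,f_2,$$
with $f_1,f_2$ orthonormal. Thus $\varphi\ge1$, and the set $\{\varphi=1\}$ is the fiber of $\mathcal X$ over $J$, which is discrete.

Choose the phase of $q$ so that $\langle p,Jq\rangle>0$. Then (1) gives
$$\nabla\varphi=\sqrt{\varphi^2-1}\,(f_1+\Phi f_2).$$
By (11), the descending gradient line from $y$ has length at most $c^{-1}\operatorname{arccosh}\varphi(y)$, and it converges to a point where $\varphi=1$. The length bound and discreteness show that this limit is locally constant in $y$. Since $S$ is connected, $\{\varphi=1\}$ is a single point.

So $\mathcal X\cong X$ equivariantly. The group $\Gamma$ acts properly and cocompactly on $\mathcal X$, hence on $X$, and we obtain the stated fibration. The inclusion $K/K_H\subset X$ is a homotopy equivalence [Ko], so $S$ is contractible. Negative bisectional curvature implies negative Ricci curvature. By Kodaira's theorem, $K_Y$ is ample and $Y$ is projective. ∎

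### 5.3. Proof of Theorem 2

**4 ⇒ 1.** The stabilizer of a negative line is isomorphic to $U(d,1)$. It acts properly on $X$ by Kobayashi's criterion [Ko].

**1 ⇒ 2.** By the same criterion, a reductive group acting properly on $X$ has real rank at most one. A finite-index subgroup of $\Gamma$ is a uniform lattice in it. Since $\Gamma$ is non-elementary, this group is simple of rank one up to a compact factor.

**2 ⇒ 3.** A finite cover of $Y$ is homotopy equivalent to a compact locally symmetric space of rank one. That space is complex hyperbolic by [CT]. By Siu's rigidity theorem [Si], the cover is itself a ball quotient, and the equality follows.

**3 ⇒ 4.** Let $\vartheta$ be the closed semipositive $(1,1)$-form with $\vartheta(\xi,\bar\xi)=|\Phi\xi|^2$, normalized to represent $-c_1(\mathcal Q)$. The bundle $\mathcal L\oplus E=\mathcal L\otimes(\mathcal O\oplus TY)$ has total real Chern class $(1-\vartheta)^{-1}$. For bundles of rank $d+1$, the class $2(d+1)c_2-dc_1^2$ is unchanged by tensoring with a line bundle. Hence
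$$2(d+1)c_2(Y)-d\,c_1(Y)^2=(d+2)[\vartheta]^2 .$$
Since $K_Y$ is ample, condition 3 forces $\mathrm{II}$ to have rank at most one everywhere.

Suppose $\mathrm{II}\not\equiv0$. Where $\mathrm{II}\ne0$, the tangent hyperplanes of $S$ depend locally on one holomorphic coordinate $t$. Write them as $\ker\alpha(t)$. Differentiation gives
$$\alpha'(t)(p)=0,\qquad \alpha'(\xi)+\alpha''(p)\,dt(\xi)=0.$$
So each fiber of $t$ is open in the ball of negative lines of $\ker\alpha\cap\ker\alpha'$. Moreover $\mathrm{II}(\xi,\xi)$ is a multiple, constant on the fiber, of $\alpha'(\xi)^2/\alpha''(p)$. Therefore, along the fiber,
$$\|\mathrm{II}\|^2\,|\alpha''(p)|^2=-c\,\langle p,p\rangle,\qquad c>0 .$$

The hypersurface $S$ is closed in $\mathbf H$. Indeed, it is a section over $S$ of the fibration just constructed in Theorem 1 and meets each negative line as in Proposition 5 when it is the hypersurface of Theorem 3, which we may take it to be: conditions 3 and 4 depend only on $\Gamma$, because $Y$ is aspherical and, by the formula above, condition 3 says that $Y$ is a ball quotient by Yau's theorem [Ya], a property of its homotopy type by [Si]. So $S$ contains the whole ball, and the last identity persists there by analyticity.

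In particular $\alpha''$ has no zero on the ball. Its dual vector in $\ker\alpha\cap\ker\alpha'$ is therefore nonpositive. It follows that $h=\log\|\mathrm{II}\|^2$ has uniformly bounded gradient along the fibers, and that $i\partial\bar\partial h=-\omega$ along them.

The kernel of $\vartheta$ is tangent to the fibers, so wedging with $\vartheta$ retains only derivatives along the fibers. Stokes' theorem and dominated convergence give
$$0=\int_Y i\partial\bar\partial\log(\|\mathrm{II}\|^2+\delta)\wedge\vartheta\wedge\omega^{d-2}\ \xrightarrow[\delta\to0]{}\ -\int_Y\vartheta\wedge\omega^{d-1}<0 .$$
This is a contradiction, so $\mathrm{II}=0$. By (1), the negative line $\mathcal Q$ is constant, and $\Gamma$ preserves it. ∎
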